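\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\T{{\mathbb T}}
\def\supp{{\rm supp}\,}
\def\conv{{\rm conv}\,}

\begin{document}

\title[Uniqueness theorems without the maximum principle]{Uniqueness theorems without the maximum principle, with applications to trigonometric series and eigenfunction expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a boundary uniqueness theorem for Poisson integrals of general first order operators. As a consequence, Cantor's uniqueness theorem holds, with no assumption on the coefficients, for multiple trigonometric series summed over the dilates of any convex body of positive curvature, and of almost every rotation of any smooth convex body or polytope. The case of the ball is Bourgain's theorem. Cantor's theorem also holds for eigenfunction expansions on every closed surface of negative curvature.
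\end{abstract}

\maketitle

\section{Introduction}

If a trigonometric series in one variable converges to zero at every point, then, by Cantor's theorem, all its coefficients vanish. The purpose of this article is to extend this fact to a large class of expansions in several variables.

Cantor's theorem can be read as a statement on harmonic functions. Convergence forces the coefficients to tend to zero, so the Abel means of the series define a harmonic function of slow growth on the unit disc $\D$, and the following result of V.~L.~Shapiro \cite{Sh63} applies.

\begin{theorem}[Shapiro]\label{shapiro}
Let $u$ be harmonic on $\D$. If $u(r\zeta)\to0$ as $r\to1-$ whenever $|\zeta|=1$, and if $\max_{|\zeta|=1}|u(r\zeta)|=o((1-r)^{-2})$, then $u=0$.
\end{theorem}

Dahlberg \cite{Da77} extended Theorem \ref{shapiro} to subharmonic functions. Borichev, Chill and Tomilov \cite{BCT} obtained theorems of this kind in which pointwise and integral conditions are mixed, and applied them to operator semigroups. They also pointed to the link with trigonometric series, which we take up here. Their proofs combine Baire's theorem with the maximum principle and harmonic measure.

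In several variables one first has to choose the partial sums. Let $d\ge2$ and $\T^d=(\R/2\pi\Z)^d$. By a {\em convex body} we mean a compact convex set $K\subset\R^d$ with $0$ in its interior, and we write $H(\xi)=\inf\{R>0:\xi\in RK\}$ for its gauge. For arbitrary complex numbers $c_n$, $n\in\Z^d$, put
\begin{equation}\label{sums}
S_R(x)=\sum_{n\in RK}c_ne^{in\cdot x},\qquad x\in\T^d .
\end{equation}

\begin{theorem}[Shapiro--Cooke, Bourgain]\label{bourgain}
Let $K$ be the Euclidean unit ball. If $S_R(x)\to0$ as $R\to\infty$ for every $x\in\T^d$, then all $c_n$ vanish.
\end{theorem}

For $d=2$ this follows from \cite{Sh57} and \cite{Co71}. For $d\ge3$ it was proved by Bourgain \cite{Bo96}, who used the estimate of B.~Connes \cite{Co76} for the coefficients. Ash and Wang \cite{AW00} extended it to Abel summability and to integrable sums. Uniqueness is also known when convergence is required over all rectangles at once, \cite{AWe72,Te91,AFR93}; see \cite{AW97a} for a survey.

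The proofs of Theorem \ref{bourgain} invert the Laplacian and then rely on mean values and on the maximum principle. These tools belong to the Euclidean norm, and we know of no earlier uniqueness theorem for the sums \eqref{sums} with arbitrary coefficients when $K$ is not an ellipsoid. We shall see that the Laplacian is not needed. What matters is a weak form of curvature.

We say that $K$ is {\em curved in rational directions} if for every $k\in\Z^d\setminus\{0\}$ there is $\gamma_k>0$ such that
\begin{equation}\label{curved}
H(\xi)\le1-\gamma_ks^2\quad\text{whenever } s>0\text{ and }\xi\pm sk\in K .
\end{equation}
No uniformity in $k$ is required. A segment is {\em rational} if it is parallel to a nonzero integer vector. Our main result is the following.

\begin{theorem}[Uniqueness for convex bodies]\label{convex}
Let $K\subset\R^d$ be a convex body. Assume that either
\begin{itemize}
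\item[(i)] $K$ is curved in rational directions, or
\item[(ii)] $d=2$ and $\partial K$ contains no rational segment.
\end{itemize}
Suppose that $S_R(x)$ has a finite limit $f(x)$ for every $x$ outside a countable set, and that $f\in L^2(\T^d)$. Then $c_n=\hat f(n)$ for all $n$. In particular, if $f=0$, then all $c_n$ vanish.
\end{theorem}

\begin{corollary}\label{bodies}
The conclusion of Theorem \ref{convex} holds for
\begin{itemize}
\item[(i)] every convex body with $C^2$ boundary of positive Gaussian curvature;
\item[(ii)] every convex polytope with no facet parallel to a nonzero integer vector;
\item[(iii)] almost every rotation of any given convex polytope, and of any given convex body with $C^\infty$ boundary;
\item[(iv)] every strictly convex body in the plane.
\end{itemize}
\end{corollary}

The cube with sides parallel to the axes is not on this list. Indeed, the coefficients of a series which converges everywhere over squares may grow faster than any power of $|n|$, \cite{AW97b}. Under a growth condition, however, the shape of $K$ plays no role.

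\begin{theorem}\label{anybody}
Let $K\subset\R^d$ be any convex body, and assume that $\sum_{|n|\le R}|c_n|^2=O(R^2)$. If $S_R(x)$ has a finite limit $f(x)$ for every $x$, and $f\in L^2(\T^d)$, then $c_n=\hat f(n)$ for all $n$.
\end{theorem}

Thus a double trigonometric series with bounded coefficients is trivial if its square partial sums tend to zero everywhere.

The method is not restricted to the torus. Rudin \cite{Ru50} proved a uniqueness theorem for a restricted class of series of spherical harmonics. In negative curvature we need no restriction.

\begin{theorem}[Uniqueness on surfaces]\label{surface}
Let $M$ be a closed connected surface of negative curvature, and let $(e_j)$ be an orthonormal basis of $L^2(M)$ with $-\Delta e_j=\mu_je_j$. Suppose that $\sum_{\mu_j\le R}c_je_j(x)$ has a finite limit $f(x)$ for every $x$ outside a countable set, and that $f\in L^2(M)$. Then $c_j=\langle f,e_j\rangle$ for all $j$.
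\end{theorem}

All these theorems rest on one local result about the boundary behaviour of Poisson integrals. Its proof uses an idea of Kozma and Olevski\u\i\ \cite{KO}, who studied subsequences of partial sums in one variable. They observed that if the partial sums of a distribution are bounded on its support, then their $L^2$-norms either stay bounded or grow very fast. We carry this idea over to every dimension by means of a commutator estimate and a nonlinear truncation in a Sobolev space of order greater than one. The second ingredient is an inequality for trigonometric polynomials with spectrum in convex position. Together they give, in particular, a short and self-contained proof of Theorem \ref{bourgain}.

The two ingredients are stated in Section \ref{secmain} and proved in Sections \ref{secpf1} and \ref{secpf2}. In Section \ref{secapp} we deduce the theorems above, and a uniqueness theorem in the polydisc. Theorem \ref{surface} also uses the observability theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN}.

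\section{Boundary behaviour of Poisson integrals}\label{secmain}

Let $M$ be a closed (compact, without boundary) smooth Riemannian manifold of dimension $d\ge2$. We write $\|\cdot\|_s$ for the norm of the $L^2$-Sobolev space $W^s=W^s(M)$. The inner product of $L^2(M)=W^0$, and its extension to $W^{-s}\times W^s$, are denoted by $\langle\cdot,\cdot\rangle$.

Let $(e_j)$ be an orthonormal basis of $L^2(M)$ consisting of smooth functions, let $\lambda_j\ge0$, and define $A$ by $Ae_j=\lambda_je_j$. We call $A$ a {\em first order operator} if the following holds for every $s\in\R$:
\begin{itemize}
\item[(A1)] the map $(c_j)\mapsto\sum c_je_j$ is an isomorphism from the space of sequences with $\sum(1+\lambda_j)^{2s}|c_j|^2<\infty$ onto $W^s$;
\item[(A2)] for every $\chi\in C^\infty(M)$, the commutator $[A,\chi]$ is bounded on $W^s$.
\end{itemize}

\begin{example}\label{ex}
(a) Let $H$ be the gauge of a convex body, and let $Ae^{in\cdot x}=H(n)e^{in\cdot x}$ on $\T^d$, equipped with normalized measure. Since $H(n)$ is comparable to $|n|$, we have (A1). Since $H$ is Lipschitz, the $n$-th Fourier coefficient of $[A,\chi]g$ is at most $C\sum_k|k|\,|\hat\chi(k)|\,|\hat g(n-k)|$ in modulus. So (A2) follows from the inequality $(1+|n|)^s\le(1+|k|)^{|s|}(1+|n-k|)^s$.

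(b) If $V\in C^\infty(M)$ and $V>0$, then $A=(-\Delta+V)^{1/2}$ is an elliptic pseudodifferential operator of order one, \cite{Se67}. Hence it satisfies (A1) and (A2).
\end{example}

We consider sequences $(c_j)$ such that
\begin{equation}\label{growth}
\sum_{\lambda_j\le R}|c_j|^2=O(R^2),\qquad R\to\infty .
\end{equation}
Then $F=\sum c_je_j$ belongs to $W^{-s}$ for every $s>1$. Its {\em Poisson integral} is the smooth function
$$
u(t,x)=(e^{-tA}F)(x)=\sum_jc_je^{-t\lambda_j}e_j(x),\qquad t>0,\ x\in M .
$$

\begin{theorem}\label{main}
Let $A$ be a first order operator, let $U\subset M$ be open, let $E\subset U$ be countable, and let $f\in L^2(U)$. Assume that
\begin{enumerate}
\item\label{h1} $(c_j)$ satisfies \eqref{growth}, with $o(R^2)$ in place of $O(R^2)$ if $E\ne\emptyset$;
\item\label{h2} $\sup_{0<t\le2}|u(t,x)|<\infty$ for every $x\in U\setminus E$;
\item\label{h3} $\lim_{t\to0+}u(t,x)=f(x)$ for almost every $x\in U$.
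\end{enumerate}
Then $F=f$ on $U$ in the sense of distributions.
\end{theorem}

\begin{remark}
The operators $e^{-tA}$ need not preserve positivity, and $u$ need not solve a differential equation. Some growth condition is indispensable. For $A=\sqrt{-\Delta}$ on $\T^d$, the function $u(t,x)=\sum_{m\ge1}me^{-tm}\sin mx_1$ tends to zero at every point, and the sum in \eqref{growth} is of order $R^3$.
\end{remark}

For a convergent series, condition \eqref{growth} has to be derived from the convergence itself. On the torus this is done by the next proposition. A set $\Lambda\subset\Z^d$ is {\em in convex position} if no point of $\Lambda$ lies in the convex hull of the others. We call $\Lambda$ {\em $L$-convex} if no $n\in\Lambda$ lies in the convex hull of $\{m\in\Lambda:0<|m-n|\le L\}$. The {\em spectrum} of a distribution $v$ on $\T^d$ is the set $\{n:\hat v(n)\neq0\}$.

\begin{proposition}\label{prop}
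For every nonempty open set $\Omega\subset\T^d$ there is $L\ge1$ such that
$$
\|p\|_{L^2(\T^d)}\le L\,\|p\|_{L^2(\Omega)}
$$
for every trigonometric polynomial $p$ with $L$-convex spectrum.
\end{proposition}

\begin{remark}
For spectra on circles and spheres, this is the inequality behind the Cantor--Lebesgue theorems of Cooke \cite{Co71}, Zygmund \cite{Zy72} and Connes \cite{Co76}.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{secpf1}

The letter $C$ stands for constants which do not depend on the parameters $t$, $\eta$ and $\sigma$ used below. We write $u(t)=u(t,\cdot)$. By (A1), for fixed $s'\le s$,
\begin{equation}\label{smooth}
\|e^{-tA}g\|_s\le Ct^{s'-s}\|g\|_{s'},\qquad 0<t\le2 .
\end{equation}
Summing over dyadic blocks, we obtain from \eqref{growth} that for fixed $s>-1$,
\begin{equation}\label{unorm}
\|u(t)\|_s\le Ct^{-1-s},\qquad 0<t\le2 .
\end{equation}
If \eqref{growth} holds with $o(R^2)$, then in the same way $\|u(t)\|_0=o(1/t)$.

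We need three lemmas. The first one allows us to localize.

\begin{lemma}\label{commut}
Assume \eqref{growth}. Let $\chi\in C^\infty(M)$, and put $r_t=\chi u(t)-e^{-tA}(\chi F)$. Then, for fixed $s\ge0$,
$$
\|r_t\|_s\le Ct^{-s},\qquad0<t\le2 .
$$
\end{lemma}

\begin{proof}
Differentiating $\tau\mapsto e^{-(t-\tau)A}(\chi u(\tau))$ in $W^{-3}$, we find that
$$
r_t=\int_0^te^{-(t-\tau)A}[A,\chi]u(\tau)\,d\tau .
$$
We estimate the $W^s$-norm of the integrand by (A2), \eqref{smooth} and \eqref{unorm}. For $\tau<t/2$ it is at most $Ct^{-s-1/2}\|u(\tau)\|_{-1/2}\le Ct^{-s-1/2}\tau^{-1/2}$. For $\tau\ge t/2$ it is at most $C\|u(\tau)\|_s\le Ct^{-1-s}$. It remains to integrate.
\end{proof}

\begin{lemma}\label{dual}
If $G\in W^{-5/4}$, $w\in W^{5/4}$ and $0<\eta\le1$, then
$$
|\langle G,w\rangle|\le C\bigl(\|w\|_0+\eta^{5/4}\|w\|_{5/4}\bigr)\sup_{0<\tau\le\eta}\frac{\tau}{\eta}\,\|e^{-\tau A}G\|_0 .
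$$
\end{lemma}

\begin{proof}
Denote the supremum by $m$. Let $\Pi_0$ be the spectral projection of $A$ for $[0,1/\eta]$, and let $\Pi_i$, $i\ge1$, be the one for $(2^{i-1}/\eta,2^i/\eta]$. Taking $\tau=2^{-i}\eta$, we get $\|\Pi_iG\|_0\le e\,2^im$ for all $i\ge0$. Moreover, $\|\Pi_0w\|_0\le\|w\|_0$, and $\|\Pi_iw\|_0\le C(2^{-i}\eta)^{5/4}\|w\|_{5/4}$ for $i\ge1$. Now sum $|\langle\Pi_iG,\Pi_iw\rangle|$ over $i$.
\end{proof}

The third lemma is a special case of the theorem of Bourdaud and Meyer \cite{BM91} that $v\mapsto|v|$ is bounded on $W^s$ for $0\le s<3/2$. We give a direct proof.

\begin{lemma}\label{modulus}
Let $v\in C^\infty(M)$ be real, let $0<t\le1$, and assume that $\|v\|_s\le bt^{-s}$ for $s=0,1,2$. Then $\|\,|v|\,\|_{5/4}\le Cbt^{-5/4}$, where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Since $\psi|v|=|\psi v|$ for $\psi\ge0$, a partition of unity reduces the claim to the case $v\in C_c^\infty(\R^d)$.

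Consider first a real $v\in C_c^\infty(\R)$. Let $z_1<\dots<z_m$ be zeros of $v$, and let $z_0<z_1$ lie to the left of the support. By Rolle's theorem, $v'$ vanishes somewhere in each interval $(z_{i-1},z_i)$, so that $|v'(z_i)|^2\le2\int_{z_{i-1}}^{z_i}|v'v''|$. Hence
\begin{equation}\label{zeros}
\sum_{v(z)=0}|v'(z)|^2\le2\int_\R|v'v''| .
\end{equation}
The derivative of $|v|$ is $g=v'\,{\rm sgn}\,v$. Let $y>0$. If $v$ has no zero in $[x,x+y]$, then $|g(x+y)-g(x)|\le\int_x^{x+y}|v''|$. If $v$ has a zero $z$ there, then
$$
|g(x+y)-g(x)|\le2|v'(z)|+\int_x^{x+y}|v''| .
$$
Squaring, integrating and using \eqref{zeros}, we obtain
$$
\int_\R|g(x+y)-g(x)|^2\,dx\le16y\int_\R|v'v''|+2y^2\int_\R|v''|^2 .
$$

Now let $v\in C_c^\infty(\R^d)$. Let $g=\partial_l|v|$, and let $\omega(y)$ be the squared $L^2$-norm of the difference between $g$ and its translate by $y$ in the $l$-th variable. We apply the last inequality on the lines parallel to the $l$-th axis and integrate over these lines. This gives $\omega(y)\le Cb^2t^{-3}y$ for $y\le t$. For all $y$ we have $\omega(y)\le4\|g\|_0^2\le Cb^2t^{-2}$. By Plancherel's theorem,
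$$
\int_{\R^d}|\xi_l|^{1/2}|\hat g(\xi)|^2\,d\xi=C\int_0^\infty\omega(y)\,y^{-3/2}\,dy\le Cb^2t^{-5/2}.
$$
Summation over $l$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1:} We show that if $\chi\in C_c^\infty(U)$ and $\chi F\in L^2$, then $\chi F=\chi f$. By Lemma \ref{commut}, the functions $\chi u(t)=e^{-tA}(\chi F)+r_t$ are bounded in $L^2$. They tend to $\chi f$ almost everywhere, and therefore weakly. They also tend to $\chi F$ as distributions, and the claim follows.

\medskip

Let $Z\subset U$ be the support of the distribution $F-f$ on $U$. From now on we suppose that $Z\ne\emptyset$, and we look for a contradiction.

\medskip

{\bf Step 2:} The sets
$$
Z_N=\{x\in Z:|u(t,x)|\le N\text{ for }0<t\le2\},\qquad N=1,2,\dots,
$$
are closed in the locally compact space $Z$. By assumption \eqref{h2}, they cover $Z\setminus E$. Baire's theorem yields an open set $B\subset U$ such that $Z\cap B$ is nonempty, and either is a single point of $E$ or lies in some $Z_N$.

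Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ near some point of $Z$. Put
$$
G=\chi(F-f),\qquad b(t)=1+\|e^{-tA}G\|_0 .
$$
Then $G\in W^{-5/4}$, $G\ne0$ and $\supp G\subset Z\cap B$. By Lemma \ref{commut} and \eqref{smooth},
\begin{equation}\label{split}
\chi u(t)=e^{-tA}G+\rho_t,\qquad\|\rho_t\|_s\le Ct^{-s}\quad(0\le s\le2,\ 0<t\le2),
\end{equation}
where $\rho_t=r_t+e^{-tA}(\chi f)$. In particular, $b(t)=O(1/t)$, and $b(t)=o(1/t)$ if $E\ne\emptyset$.

\medskip

{\bf Step 3:} We rule out the case where $Z\cap B$ is a point of $E$. In local coordinates centred at this point, $G$ is a finite linear combination of derivatives of the Dirac mass. Let $\partial^\alpha$ occur with a nonzero coefficient. Take $\psi\in C_c^\infty(\R^d)$ equal to $x^\alpha$ near $0$, and put $w(x)=\psi(x/\eta)$. Then $|\langle G,w\rangle|$ is bounded away from zero as $\eta\to0$. On the other hand, $\|w\|_0+\eta^{5/4}\|w\|_{5/4}\le C\eta^{d/2}\le C\eta$. Lemma \ref{dual} gives
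$$
|\langle G,w\rangle|\le C\sup_{0<\tau\le\eta}\tau b(\tau)\to0,\qquad\eta\to0,
$$
which is impossible. Thus $Z\cap B\subset Z_N$ for some $N$.

\medskip

{\bf Step 4:} We prove that for $0<t\le1$,
\begin{equation}\label{key}
b(t)^2\le C\sup_{0<\tau\le\eta}\frac\tau\eta\,b(\tau),\qquad\text{where }\eta=t\,b(t)^{-4/5}.
\end{equation}

Let $v=\chi u(2t)$. Since $e^{-2tA}G=e^{-tA}(e^{-tA}G)$, it follows from \eqref{smooth} and \eqref{split} that $\|v\|_s\le Cb(t)t^{-s}$ for $s=0,1,2$. For real $y$ let
$$
T(y)=\tfrac12\bigl(|y+N+1|-|y-N-1|\bigr).
$$
Thus $|T|\le N+1$, and $T(y)=y$ for $|y|\le N+1$. Put $\tilde v=T({\rm Re}\,v)+iT({\rm Im}\,v)$. Applying Lemma \ref{modulus} to ${\rm Re}\,v\pm(N+1)$ and ${\rm Im}\,v\pm(N+1)$, we see that the function $w=\tilde v-\rho_{2t}$ satisfies
\begin{equation}\label{wnorm}
\|w\|_0\le C,\qquad\|w\|_{5/4}\le Cb(t)t^{-5/4}=C\eta^{-5/4}.
\end{equation}

We have $|v|\le N$ on $\supp G$. By continuity, $v=\tilde v$ in a neighbourhood of $\supp G$, and so $\langle G,v\rangle=\langle G,\tilde v\rangle$. Therefore
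$$
\|e^{-tA}G\|_0^2=\langle G,e^{-2tA}G\rangle=\langle G,v-\rho_{2t}\rangle=\langle G,w\rangle .
$$
Now \eqref{key} follows from Lemma \ref{dual} and \eqref{wnorm}, because $\eta\le1$ and the supremum in \eqref{key} is at least $1$.

\medskip

{\bf Step 5:} We deduce that $b$ is bounded. For $0<\sigma\le1$ put
$$
Q(\sigma)=\sup_{0<t\le1}t^\sigma b(t).
$$
By Step 2, $Q(1)<\infty$. The supremum in \eqref{key} is at most $Q(\sigma)\eta^{-\sigma}$, and $\eta^{-\sigma}\le t^{-\sigma}b(t)^{4/5}$. Hence $b(t)^{6/5}\le C_0Q(\sigma)t^{-\sigma}$, where $C_0$ is the constant from \eqref{key}. This means that
$$
Q(5\sigma/6)\le\bigl(C_0Q(\sigma)\bigr)^{5/6},\qquad0<\sigma\le1 .
$$
By induction, $Q((5/6)^k)\le\max\{Q(1),C_0^5\}$ for all $k$. Letting $k\to\infty$ with $t$ fixed, we obtain $b(t)\le\max\{Q(1),C_0^5\}$ for $0<t\le1$.

Consequently $G\in L^2$, and so $\chi F\in L^2$. By Step 1 we have $G=0$, contrary to Step 2. Hence $Z$ is empty.
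\end{proof}

\section{Proof of Proposition \ref{prop}}\label{secpf2}

We begin with a qualitative statement.

\begin{lemma}\label{uc}
Let $v$ be a distribution on $\T^d$ whose spectrum is in convex position. If $v$ vanishes on a nonempty open set, then $v=0$.
\end{lemma}

\begin{proof}
Suppose not. Convolving with a smooth bump of small support, we get a smooth counterexample. Among the smooth counterexamples choose one, $v$, whose spectrum $\Lambda$ has an affine hull of least dimension. Let $v$ vanish on the nonempty open set $\Omega$. After multiplication by a character we may assume that $0\in\Lambda$. Since $v$ is not constant, the linear span $X$ of $\Lambda$ is not $\{0\}$.

The origin is an extreme point of $\conv\Lambda$, so it is not an interior point of $\conv\Lambda$ relative to $X$. Hence there is $\theta\in X\setminus\{0\}$ with $k\cdot\theta\ge0$ for all $k\in\Lambda$. Fix $x\in\Omega$. The function
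$$
z\mapsto\sum_{k\in\Lambda}\hat v(k)e^{ik\cdot x}e^{izk\cdot\theta}
$$
is holomorphic in the upper half-plane and continuous on its closure. For real $z$ it equals $v(x+z\theta)$, so it vanishes on an interval, and thus identically. Letting $z\to i\infty$, we find that
$$
v_0(x):=\sum_{k\in\Lambda,\ k\cdot\theta=0}\hat v(k)e^{ik\cdot x}=0,\qquad x\in\Omega .
$$
But $\hat v_0(0)\ne0$, and the spectrum of $v_0$ lies in $X\cap\theta^\perp$. This contradicts the choice of $v$.
\end{proof}

To pass to an inequality we use weak limits of translates, in the manner of Beurling \cite{Be89}.

\begin{proof}[Proof of Proposition \ref{prop}]
Suppose that the claim is false. Then for every integer $j\ge1$ there is a trigonometric polynomial $p_j$ with $j$-convex spectrum $\Lambda_j$ such that $\|p_j\|_{L^2(\T^d)}=1$ and $\|p_j\|_{L^2(\Omega)}\le1/j$.

\medskip

{\bf Step 1:} We find a good centre in $\Lambda_j$. Fix a nonzero $\chi\in C_c^\infty(\Omega)$ with $|\chi|\le1$, and put $q_j=\chi p_j$. Let $\kappa(k)$ be the multiple of $(1+|k|)^{-d-1}$ whose sum over $\Z^d$ is $1$, and let
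$$
D_j(n)=\sum_{k\in\Z^d}\kappa(k)\bigl(|\hat p_j(n+k)|^2+j^2|\hat q_j(n+k)|^2\bigr).
$$
By Parseval's identity, $\sum_nD_j(n)\le2=2\sum_{n\in\Lambda_j}|\hat p_j(n)|^2$. So there is $n_j\in\Lambda_j$ with $D_j(n_j)\le2|\hat p_j(n_j)|^2$.

\medskip

{\bf Step 2:} Put $v_j(x)=e^{-in_j\cdot x}p_j(x)/\hat p_j(n_j)$. By Step 1, the sequence $(v_j)$ is bounded in $W^{-(d+1)/2}$, and $\chi v_j\to0$ in this space. Let $v$ be the weak limit of a subsequence. Then $\hat v(0)=1$ and $\chi v=0$.

Every finite subset of the spectrum of $v$ lies in $\Lambda_j-n_j$ for all large $j$ in the subsequence. Since $\Lambda_j$ is $j$-convex, the spectrum of $v$ is in convex position. This contradicts Lemma \ref{uc}.
\end{proof}

\section{Applications}\label{secapp}

\subsection{Radial uniqueness in the polydisc}

We start with an analogue of Theorem \ref{shapiro} in several variables. It uses only one radius for each point of the distinguished boundary.

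\begin{theorem}
Let $h$ be a continuous function on $\D^d$ which is harmonic in each variable, and put $h_r(x)=h(re^{ix_1},\dots,re^{ix_d})$. Assume that
\begin{enumerate}
\item $\lim_{r\to1-}h_r(x)=0$ for every $x\in\T^d$;
\item $\|h_r\|_{L^2(\T^d)}=O((1-r)^{-1})$ as $r\to1-$.
\end{enumerate}
Then $h=0$.
\end{theorem}

\begin{proof}
Expand $h$ as $\sum c_nr_1^{|n_1|}\cdots r_d^{|n_d|}e^{in\cdot x}$, and let $H(n)=|n_1|+\dots+|n_d|$. For $r=e^{-t}$ we have $h_r(x)=\sum c_ne^{-tH(n)}e^{in\cdot x}$. The second assumption, with $t=1/R$, gives \eqref{growth}. Now apply Theorem \ref{main} to the operator of Example \ref{ex}(a).
\end{proof}

\subsection{Multiple trigonometric series}

Let $A$ be a first order operator, assume \eqref{growth}, and put $S_R=\sum_{\lambda_j\le R}c_je_j$. By (A1) and the Cauchy--Schwarz inequality, the series for $u(t,x)$ converges absolutely. Hence
\begin{equation}\label{abel}
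u(t,x)=t\int_0^\infty e^{-tR}S_R(x)\,dR .
\end{equation}
So if $S_R(x)$ has a finite limit $f(x)$, then $u(t,x)$ is bounded in $t$ and tends to $f(x)$ as $t\to0+$. For the operator of Example \ref{ex}(a), the $S_R$ are the sums \eqref{sums}.

\begin{proof}[Proof of Theorem \ref{anybody}]
By \eqref{abel}, Theorem \ref{main} applies with $U=\T^d$ and $E=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
By \eqref{abel} and Theorem \ref{main}, it is enough to prove that
\begin{equation}\label{goal}
\sum_{H(n)\le R}|c_n|^2=o(R^2).
\end{equation}

{\bf Step 1:} The closed sets $\{x:\sup_R|S_R(x)|\le N\}$ cover $\T^d$ up to a countable set. By Baire's theorem, one of them contains a nonempty open set $\Omega$. By dominated convergence,
\begin{equation}\label{cauchy}
\|S_{R'}-S_R\|_{L^2(\Omega)}\to0,\qquad R,R'\to\infty .
\end{equation}
Let $L$ be the number which Proposition \ref{prop} assigns to $\Omega$.

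\medskip

{\bf Step 2:} There are only finitely many sets $P\subset\{k\in\Z^d:0<|k|\le L\}$ with $0\in\conv P$. For each of them write $0=\sum\alpha_ik_i$ as a convex combination of points of $P$ with $\alpha_1>0$, and put $k_P=k_1$, $s_P=\alpha_1$. Then $\pm s_Pk_P\in\conv P$, because $0\in\conv P$ and
$$
s_Pk_P=\alpha_1k_1+(1-\alpha_1)\cdot0,\qquad-s_Pk_P=\alpha_1\cdot0+\sum_{i>1}\alpha_ik_i .
$$
It follows that if a set $\Lambda\subset\Z^d\cap RK$ is not $L$-convex, then
\begin{equation}\label{chord}
n\pm s_Pk_P\in RK\quad\text{for some }n\in\Lambda\text{ and some }P .
\end{equation}

{\bf Step 3:} Assume (i), and put $\delta=\min_P\gamma_{k_P}s_P^2>0$. We claim that the layers
$$
\Lambda_i=\{n\in\Z^d:(i-1)\delta<H(n)^2\le i\delta\},\qquad i\ge1,
$$
are $L$-convex. If $\Lambda_i$ is not, then \eqref{chord} holds with $R^2=i\delta$. By \eqref{curved}, $H(n)/R\le1-\delta/R^2$. Hence $H(n)^2\le RH(n)\le R^2-\delta$, which contradicts $n\in\Lambda_i$.

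By Proposition \ref{prop} and \eqref{cauchy}, $\sum_{n\in\Lambda_i}|c_n|^2\to0$ as $i\to\infty$. Since $RK$ meets only $O(R^2)$ layers, we obtain \eqref{goal}.

\medskip

{\bf Step 4:} Assume that $\partial K$ contains no rational segment. Then each set $\Lambda=\{n\in\Z^d:H(n)=R\}$, $R>0$, is $L$-convex. Otherwise \eqref{chord} would give a rational segment in $RK$ with midpoint on the boundary, and such a segment lies entirely in the boundary. By Proposition \ref{prop} and \eqref{cauchy}, $c_n\to0$ as $|n|\to\infty$. For $d=2$ this implies \eqref{goal}.
\end{proof}

\begin{remark}
Step 4 proves a Cantor--Lebesgue theorem in every dimension: if $\partial K$ contains no rational segment and the sums \eqref{sums} converge outside a countable set, then $\sum_{H(n)=R}|c_n|^2\to0$. For $d\ge3$ this does not yield \eqref{goal}, and we do not know whether Theorem \ref{convex} holds for all such bodies. Nor do we know whether $f\in L^2$ can be weakened to $f\in L^1$, as is possible for everywhere convergent spherical sums, \cite{AW00}.
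\end{remark}

\begin{proof}[Proof of Corollary \ref{bodies}]
Part (iv) is contained in case (ii) of Theorem \ref{convex}. For the other parts, call a unit vector $\theta$ {\em good} if there is $\gamma>0$ such that $H(\xi)\le1-\gamma s^2$ whenever $s>0$ and $\xi\pm s\theta\in K$. We have to show that all rational directions are good. Note that $s$ is bounded by the diameter of $K$.

If $K$ is a polytope, then $H=\max_i\ell_i$, with one linear form $\ell_i$ for each facet. If $\xi\pm s\theta\in K$, then $\ell_i(\xi)\le1-s|\ell_i(\theta)|$ for all $i$. So $\theta$ is good unless it is parallel to a facet. This proves (ii), and shows that almost every $\theta$ is good.

Now let $\partial K$ be of class $C^2$, with outer unit normal $\nu$ and second fundamental form ${\rm II}\ge0$. We claim that $\theta$ is good if
\begin{equation}\label{second}
{\rm II}_x(\theta,\theta)>0\quad\text{for all }x\in\partial K\text{ with }\theta\cdot\nu(x)=0 .
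\end{equation}
Indeed, $\partial_\theta^2H\ge0$, and by \eqref{second} the function $|\partial_\theta H|+\partial_\theta^2H$ has a positive minimum on the set $\{1/2\le H\le1\}$. By Taylor's formula there are $\gamma,s_0>0$ such that
$$
\max_\pm H(\xi\pm s\theta)\ge H(\xi)+\gamma s^2
$$
for $\xi$ in this set and $s\le s_0$. After decreasing $\gamma$, the required inequality also holds when $s>s_0$, by convexity of $K$, and when $H(\xi)<1/2$. This proves the claim, and with it (i).

Next let $\partial K$ be of class $C^\infty$. Consider the smooth manifold
$$
\Sigma=\{(x,\theta)\in\partial K\times S^{d-1}:\theta\cdot\nu(x)=0\}
$$
and its projection $(x,\theta)\mapsto\theta$. A vector $(x',\theta')$ tangent to $\Sigma$ at $(x,\theta)$ satisfies $\theta'\cdot\nu(x)=-{\rm II}_x(\theta,x')$. If ${\rm II}_x(\theta,\theta)=0$, then ${\rm II}_x(\theta,\cdot)=0$, because the form is semidefinite. In that case the differential of the projection misses $\nu(x)\in T_\theta S^{d-1}$, so $\theta$ is a critical value. By Sard's theorem, \eqref{second} holds for almost every $\theta$.

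Thus almost every direction is good for the bodies in (iii). Since there are only countably many rational directions, almost every rotation of such a body is curved in all of them.
\end{proof}

\subsection{Eigenfunction expansions}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, let $V\in C^\infty(M)$ be real, and let $P=-\Delta+V$. The unitary group $(e^{-itP})_{t\in\R}$ is {\em observable} from an open set $\Omega$ if there are $T,C_\Omega>0$ such that
\begin{equation}\label{obs}
\|g\|_0^2\le C_\Omega\int_0^T\|e^{-itP}g\|_{L^2(\Omega)}^2\,dt,\qquad g\in L^2(M).
\end{equation}
In \cite{BCT}, uniqueness theorems give information on operator semigroups. The next result goes in the opposite direction.

\begin{theorem}\label{eigen}
Assume that $(e^{-itP})_{t\in\R}$ is observable from every nonempty open subset of $M$. Let $(e_j)$ be an orthonormal basis of $L^2(M)$ with $Pe_j=\mu_je_j$. If $\sum_{\mu_j\le R}c_je_j(x)$ has a finite limit $f(x)$ for every $x$ outside a countable set, and $f\in L^2(M)$, then $c_j=\langle f,e_j\rangle$ for all $j$.
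\end{theorem}

\begin{proof}
Adding a constant to $V$, we may assume that $V>0$. By Example \ref{ex}(b), $A=P^{1/2}$ is a first order operator, with $\lambda_j^2=\mu_j$. Put $S_R=\sum_{\lambda_j\le R}c_je_j$. As before, Baire's theorem gives a nonempty open set $\Omega$ for which \eqref{cauchy} holds.

Take $T$ and $C_\Omega$ from \eqref{obs}, define $\delta>0$ by $4C_\Omega T^3\delta^2=1$, and put
$$
p_m=\sum_{(m-1)\delta<\mu_j\le m\delta}c_je_j,\qquad m\ge1 .
$$
For $0\le t\le T$ we have $\|e^{-itP}p_m-e^{-itm\delta}p_m\|_0\le T\delta\|p_m\|_0$. So \eqref{obs} gives
$$
\|p_m\|_0^2\le2C_\Omega T\|p_m\|_{L^2(\Omega)}^2+\tfrac12\|p_m\|_0^2 .
$$
By \eqref{cauchy}, $\|p_m\|_0\to0$. Summing over $m\le R^2/\delta+1$, we obtain $\sum_{\lambda_j\le R}|c_j|^2=o(R^2)$. The claim follows from \eqref{abel} and Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Dyatlov, Jin and Nonnenmacher \cite{DJN} proved that on a closed connected surface with Anosov geodesic flow, and so on every such surface of negative curvature, \eqref{obs} holds for $P=-\Delta$, every $T>0$ and every nonempty open set $\Omega$. (Orientability is immaterial, since the estimate descends from the orientable double cover.) Hence Theorem \ref{eigen} applies.
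\end{proof}

\begin{remark}
Anantharaman and Maci\`a \cite{AM14} proved \eqref{obs} on $\T^d$ for every smooth real potential $V$ and every nonempty open set $\Omega$. Thus Cantor's theorem also holds for expansions in the eigenfunctions of any Schr\"odinger operator with smooth potential on $\T^d$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM14} N.~Anantharaman and F.~Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. \textbf{16} (2014), 1253--1288.

\bibitem{AFR93} J.~M.~Ash, C.~Freiling and D.~Rinne, \emph{Uniqueness of rectangularly convergent trigonometric series}, Ann. of Math. \textbf{137} (1993), 145--166.

\bibitem{AW97a} J.~M.~Ash and G.~Wang, \emph{A survey of uniqueness questions in multiple trigonometric series}, Contemp. Math. \textbf{208} (1997), 35--71.

\bibitem{AW97b} J.~M.~Ash and G.~Wang, \emph{One and two dimensional Cantor--Lebesgue type theorems}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1663--1674.

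\bibitem{AW00} J.~M.~Ash and G.~Wang, \emph{Some spherical uniqueness theorems for multiple trigonometric series}, Ann. of Math. \textbf{151} (2000), 1--33.

\bibitem{AWe72} J.~M.~Ash and G.~V.~Welland, \emph{Convergence, uniqueness, and summability of multiple trigonometric series}, Trans. Amer. Math. Soc. \textbf{163} (1972), 401--436.

\bibitem{Be89} A.~Beurling, \emph{The collected works of Arne Beurling. Vol.~2: Harmonic analysis}, Birkh\"auser, Boston, 1989.

\bibitem{BCT} A.~Borichev, R.~Chill and Yu.~Tomilov, \emph{Uniqueness theorems for (sub-)harmonic functions with applications to operator theory}, Proc. London Math. Soc. \textbf{95} (2007), 687--708; arXiv:math/0512460.

\bibitem{BM91} G.~Bourdaud and Y.~Meyer, \emph{Fonctions qui op\`erent sur les espaces de Sobolev}, J. Funct. Anal. \textbf{97} (1991), 351--360.

\bibitem{Bo96} J.~Bourgain, \emph{Spherical summation and uniqueness of multiple trigonometric series}, Internat. Math. Res. Notices (1996), no.~3, 93--107.

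\bibitem{Co76} B.~Connes, \emph{Sur les coefficients des s\'eries trigonom\'etriques convergentes sph\'eriquement}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976), 159--161.

\bibitem{Co71} R.~Cooke, \emph{A Cantor--Lebesgue theorem in two dimensions}, Proc. Amer. Math. Soc. \textbf{30} (1971), 547--550.

\bibitem{Da77} B.~E.~J.~Dahlberg, \emph{On the radial boundary values of subharmonic functions}, Math. Scand. \textbf{40} (1977), 301--317.

\bibitem{DJN} S.~Dyatlov, L.~Jin and S.~Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022), 361--465.

\bibitem{KO} G.~Kozma and A.~Olevski\u\i, \emph{Cantor uniqueness and multiplicity along subsequences}, arXiv:1804.06902.

\bibitem{Ru50} W.~Rudin, \emph{Uniqueness theory for Laplace series}, Trans. Amer. Math. Soc. \textbf{68} (1950), 287--303.

\bibitem{Se67} R.~T.~Seeley, \emph{Complex powers of an elliptic operator}, Proc. Sympos. Pure Math. \textbf{10}, Amer. Math. Soc., 1967, 288--307.

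\bibitem{Sh57} V.~L.~Shapiro, \emph{Uniqueness of multiple trigonometric series}, Ann. of Math. \textbf{66} (1957), 467--480.

\bibitem{Sh63} V.~L.~Shapiro, \emph{The uniqueness of functions harmonic in the interior of the unit disk}, Proc. London Math. Soc. \textbf{13} (1963), 639--652.

\bibitem{Te91} Sh.~T.~Tetunashvili, \emph{On some multiple function series and the solution of the uniqueness problem for Pringsheim convergence of multiple trigonometric series}, Mat. Sb. \textbf{182} (1991), 1158--1176.

\bibitem{Zy72} A.~Zygmund, \emph{A Cantor--Lebesgue theorem for double trigonometric series}, Studia Math. \textbf{43} (1972), 173--178.

\end{thebibliography}

\end{document}
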